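# On finite homomorphic images of normal subgroups of the multiplicative group of a division ring

Claude

*Autonomous unpublished manuscript*

### Introduction

In this paper we determine the origin of all nonabelian finite simple quotients of normal subgroups of $D^\#$, the multiplicative group of an arbitrary division ring $D$. The point of departure is the following result.

THEOREM 1 (A. Rapinchuk, Y. Segev and G. Seitz [12]). *If $D$ is finite dimensional over its center, then every finite quotient of $D^\#$ is solvable.*

Nonabelian simple quotients had been excluded earlier by Segev [13], under a condition on the commuting graph that was verified by Segev and Seitz [14]. This completed the proof of the Margulis–Platonov conjecture for $\mathrm{SL}_{1,D}$. A proof of that conjecture for all groups over global fields was recently announced in [8]. The method of [13] was turned into a way of producing valuations in [11], [12] and [3]. The valuations there come from normal subgroups of finite index in $D^\#$, with $D$ finite dimensional.

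We remove two restrictions in Theorem 1. The group $D^\#$ is replaced by any normal subgroup, of finite or infinite index, and $D$ is arbitrary. The conclusion must then be modified. If $\Gamma$ is a linearly ordered group and $D$ is a Malcev–Neumann series ring over $\Gamma$, then the valuation maps $D^\#$ onto $\Gamma$. Since free groups can be ordered, every finite group is a quotient of some $D^\#$. We show that valuations are the only source of nonabelian finite simple quotients.

A *valuation ring* of $D$ is a subring $V$ such that $z\in V$ or $z^{-1}\in V$, for all $z\in D^\#$. Write $V^\times$ for its group of units. If $H\le D^\#$ normalizes $V$, then $H/(H\cap V^\times)$ is a linearly ordered group, whose positive cone is the image of $H\cap V$.

THEOREM A. *Let $D$ be any division ring, let $H$ be a normal subgroup of $D^\#$, and let $\varphi$ be a homomorphism of $H$ onto a nonabelian finite simple group $L$. Then $D$ has a valuation ring $V$, normalized by $H$, such that $\varphi$ factors through the linearly ordered group $H/(H\cap V^\times)$.*

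COROLLARY B. *Let $D$ be a division ring that is algebraic over its center. Then every finite quotient of every normal subgroup of $D^\#$ is solvable.*

Corollary B contains Theorem 1, and its analogues for $\mathrm{SL}_1(D)$ and $[D^\#,D^\#]$ over arbitrary fields. According to [9], algebraic division rings need not be locally finite dimensional. Thus even the case $H=D^\#$ does not follow from Theorem 1 by passing to subrings. We have not been able to replace "normal" by "subnormal". Nor do we settle the conjecture of [12] that finite quotients of all reductive groups over infinite fields are solvable.

The proof does not use Theorem 1 or the results of [14]. The classification of finite simple groups enters once, through the generation theorem 1.5.

The proof is organized around the normalizer $M$ of $\ker\varphi$ in $D^\#$. Section 1 contains notation and quoted results. In Section 2 we show that $M$ is *rigid*, that is, $1+a\in M\cup Ma$ for $a\notin M$. This is the step that allows $H$ to have infinite index. In Sections 3 and 4 we construct a proper valuation ring adapted to $\varphi$, first when $M$ has index at least three and then when it has index at most two. In Section 5 we refine this ring and prove Theorem A and Corollary B.

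## 1. Notation and preliminaries

Throughout, $D,H,L,\varphi$ are as in Theorem A, $G=D^\#$ and $F=Z(D)$. As $D$ is noncommutative, it is infinite by Wedderburn's theorem. We identify $L$ with its group of inner automorphisms. A subgroup of $\mathrm{Aut}(L)$ normalized by $L$ is trivial or contains $L$.

(1.1) *Notation.* (1) $X$ is the set of all epimorphisms $H\to L$. The group $G$ acts on $X$ on the right by $\psi^\gamma(h)=\psi(\gamma h\gamma^{-1})$. The group $\mathrm{Aut}(L)$ acts freely on the left by composition, and the two actions commute. For $h\in H$ we have $\psi^h=\psi(h)\psi$.

(2) We write $\psi\sim\chi$ if $\chi\in\mathrm{Aut}(L)\psi$, or equivalently if $\ker\psi=\ker\chi$.

(3) We set
$$M=\{\gamma\in G:\varphi^\gamma\sim\varphi\},\qquad N=\{\gamma\in G:\varphi^\gamma=\varphi\}.$$
The equation $\varphi^\gamma=\hat\varphi(\gamma)\varphi$ defines a homomorphism $\hat\varphi:M\to\mathrm{Aut}(L)$ which extends $\varphi$ and has kernel $N$. Note that $F^\#\le N$.

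(1.2) *Remark.* Let $V$ be a valuation ring. The left $V$-submodules of $D$ form a chain. The nonunits of $V$ form an ideal $\mathfrak m_V$, and $V/\mathfrak m_V$ is a division ring. For each left ideal $J\subseteq\mathfrak m_V$, the set $1+J$ is a group. Since $x+y=(1+yx^{-1})x$, any multiplicatively closed set $V'\supseteq V$ is again a valuation ring, and $\mathfrak m_{V'}\subseteq\mathfrak m_V$.

We say that $V$ is *compatible* with a subgroup $T\le G$ if $1+\mathfrak m_V\subseteq T$.

(1.3) THEOREM (G. Turnwald [15]). *If $D$ is infinite and $T\le G$ has finite index, then $D=T-T$.*

(1.4) THEOREM (T. Gallai [4]; see [6]). *Let the edges of a finite complete graph with at least two vertices be colored so that no triangle has three different colors. Then the vertices can be partitioned into at least two parts so that the edges between any two given parts have a single color, and at most two colors occur on edges between different parts.*

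(1.5) THEOREM (R. Guralnick and W. Kantor [5]). *$L$ has a conjugacy class $C$ such that every nontrivial element of $L$ generates $L$ together with some element of $C$.*

(1.6) (1) *There are $s,t\in L$ such that $1,s,t,st^{-1}$ have four different orders.*

(2) *There are noncommuting $\rho,\tau\in L$ such that neither $\rho$ nor $\tau\rho^2$ has the same order as $\tau$.*

*Proof.* Color the edge $\{s,t\}$ of the complete graph on $L$ by the order of $st^{-1}$. If (1) fails, then 1.4 applies. By Burnside's theorem $|L|$ has at least three prime divisors. So for one of them, say $p$, no edge of color $p$ joins different parts. This is impossible, since the elements of order $p$ generate $L$.

For (2), let $p$ be the least prime divisor of $|L|$. By Frobenius' normal complement theorem, some $p$-subgroup $P$ is normalized but not centralized by a $q$-element $\rho$, where $q\ne p$ is prime. Take $\tau\in P$ not commuting with $\rho$. As $q$ is odd, $q$ divides the order of $\tau\rho^2$ modulo $P$.

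## 2. The proof that $M$ is rigid

In this section we prove

(2.1) THEOREM. *If $a\in G\setminus M$, then $1+a\in M\cup Ma$.*

We compare two facts. The first says that elements of $H$, viewed as functions on $X$, can be prescribed on small sets. Its proof uses a familiar argument going back to P. Hall [7]. The second is an identity in $D$.

(2.2) *Let $\psi\in X$ and let $\Gamma\subseteq G$ be finite. There is a set $U\subseteq X$ containing $\psi$ with the following properties, where $\tilde U=\mathrm{Aut}(L)U$.*

(1) *If $\gamma\in\Gamma$ and $\psi^\gamma\not\sim\psi$, then $\tilde U^\gamma\cap\tilde U=\emptyset$.*

(2) *If $\gamma\in\Gamma$ and $\psi^\gamma=\theta\psi$, then each $\chi\in U$ with $\chi^\gamma\sim\chi$ satisfies $\chi^\gamma=\theta\chi$.*

(3) *For $s\in L$ and $\gamma\in G$ there is $h\in H$ such that $\chi(h)=s$ for $\chi\in U^\gamma$, and $\chi(h)=1$ for $\chi\notin\tilde U^\gamma$.*

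*Proof.* Choose a finite set $E_0\subseteq H$ with $\psi(E_0)=L$ which contains an element of $\ker\psi\setminus\ker\psi^\gamma$ for each $\gamma$ as in (1). Let $E$ be the group generated by $E_0$ and the sets $\gamma E_0\gamma^{-1}$, $\gamma\in\Gamma$. Put $U=\{\chi\in X:\chi|_E=\psi|_E\}$. For $\chi\in U$ and $\gamma\in\Gamma$, the maps $\chi,\chi^\gamma$ agree on $E_0$ with $\psi,\psi^\gamma$ respectively. This gives (1) and (2).

There are only finitely many homomorphisms $E\to L$. Let $K_1,\dots,K_m$ be their kernels other than $K=E\cap\ker\psi$. Since $|E:K_i|\le|E:K|$, no $K_i$ lies in $K$, so $\psi(K_i)=L$. As $L$ is perfect, taking commutators gives $\psi(\bigcap K_i)=L$. Choose $h\in\bigcap K_i$ with $\psi(h)=s$. If $\chi(h)\ne1$, then $\chi|_E$ has kernel $K$, so $\chi\in\tilde U$. This proves (3) for $\gamma=1$. In general use $\gamma^{-1}h\gamma$.

(2.3) *Let $p_1,p_2,q_1,q_2\in G$ with $p_1-q_1=p_2-q_2$. Put $c_i=p_iq_i^{-1}$ and $d_i=q_i^{-1}p_i$. For each $\psi\in X$ there is $\chi\in X$ such that, for every group word $f$ and every $\theta\in\mathrm{Aut}(L)$,*
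$$\psi^{f(c_1,c_2)}=\theta\psi\quad\text{implies}\quad\chi^{f(d_1,d_2)}=\theta\chi.$$

*Proof.* Let $z=p_i-q_i$. If $z=0$, take $\chi=\psi$. Otherwise $c_iz=z+zq_i^{-1}z=zd_i$ for $i=1,2$, and we take $\chi=\psi^z$.

*Notation.* Until the end of this section, $a$ and $b=1+a$ are elements of $G$. We call $\psi\in X$ *split* if $\psi,\psi^a,\psi^b$ are pairwise inequivalent. To prove 2.1 we must show that no $\psi$ is split. We use without further mention that $a$ and $b$ commute.

Let $g\in H$. Apply 2.3 with $(p_1,p_2)=(gag^{-1},gbg^{-1})$ and $(q_1,q_2)=(a,b)$. Then $c_i,d_i\in H$, and for each $\psi\in X$ we obtain $\chi\in X$ with
$$(*)\qquad \psi(g)\,\psi^u(g)^{-1}=\chi^{u^{-1}}(g)\,\chi(g)^{-1}\quad\text{for both }u=a\text{ and }u=b.$$

(2.4) *If $\psi$ is split, then $\psi^{a^2}\sim\psi\sim\psi^{b^2}$.*

*Proof.* We use only $(*)$, which is symmetric in $a$ and $b$. So suppose $\psi^{a^2}\not\sim\psi$. Take $U$ as in 2.2 for $\Gamma=\{a,a^2,b,ab^{-1}\}$, and take $s,t$ as in 1.6.1. Multiplying two elements given by 2.2.3, we get $g\in H$ with value $s$ on $U$, value $t$ on $U^a$, and value $1$ off $\tilde U\cup\tilde U^a$. Now $(*)$ reads
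$$\chi^{a^{-1}}(g)\chi(g)^{-1}=st^{-1},\qquad \chi^{b^{-1}}(g)\chi(g)^{-1}=s.$$
Every value of $g$ has the order of $1$, $s$ or $t$. Hence both factors in the first equation are nontrivial, and
$$\chi\in(\tilde U^a\cup\tilde U^{a^2})\cap(\tilde U\cup\tilde U^a)=\tilde U^a.$$
Thus $\chi(g)$ has the order of $t$. Also $\chi^{b^{-1}}\in\tilde U^{ab^{-1}}$, which is disjoint from $\tilde U\cup\tilde U^a$. The second equation gives $\chi(g)^{-1}=s$, a contradiction.

(2.5) *Let $\psi$ be split and let $U$ be as in 2.2 for $\Gamma=\{a,b,ab^{-1},a^2,b^2\}$. Then the union*
$$\Omega=\tilde U\cup\tilde U^a\cup\tilde U^b\cup\tilde U^{ab}$$
*is disjoint and invariant under $a$ and $b$, and $a^2,b^2$ act trivially on it.*

*Proof.* By 2.2.1 every element of $U$ is split. By 2.4, $a^2$ and $b^2$ preserve $\tilde U$, which gives the first two assertions. By 2.2.2 there is $\theta\in\mathrm{Aut}(L)$ with $\eta^{a^2}=\theta\eta$ for all $\eta\in U$. By symmetry it remains to show that $\theta=1$.

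Suppose $\theta(s)\ne s$. Let $g\in H$ have value $s$ on $U\cup U^{a^{-1}}\cup U^{b^{-1}}$ and value $1$ off $\tilde U\cup\tilde U^a\cup\tilde U^b$. Applying $(*)$ to $\psi^{a^{-1}}$, we get $\chi$ with
$$\chi^{a^{-1}}(g)=\chi(g)\ne\chi^{b^{-1}}(g).$$
These conditions are preserved by $\mathrm{Aut}(L)$. The inequality shows that $\chi\in\Omega\setminus\tilde U$. If $\chi\in\tilde U^b\cup\tilde U^{ab}$, then exactly one side of the equality is trivial, which is absurd. So we may assume that $\chi\in U^{a^{-1}}$. Then the equality reads $\theta^{-1}(s)=s$, a contradiction.

*Proof of Theorem 2.1.* Suppose $\psi$ is split, and keep the notation of 2.5. Take $\rho,\tau$ as in 1.6.2. Let $g\in H$ have value $\tau$ on $U$, value $\rho^{-1}$ on $U^a$, and value $1$ off $\tilde U\cup\tilde U^a$. Put $A=gag^{-1}$ and $B=gbg^{-1}$.

Since $-B-a=-A-b$, we may apply 2.3 with $(p_1,p_2)=(-B,-A)$ and $(q_1,q_2)=(a,b)$. On $\Omega$ the elements $a,b,A,B$ act as involutions, so $c_1,c_2,d_1,d_2$ act as $Ba,Ab,aB,bA$.

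For $\eta\in\Omega$ let $g_0,g_1,g_2,g_3$ be the values of $g$ at $\eta,\eta^a,\eta^b,\eta^{ab}$. For $u\in G$ we have
$$\eta^{gug^{-1}}=\eta(g)\,\eta^u(g)^{-1}\,\eta^u.$$
Hence each word below sends $\eta$ to $\theta\eta$, with $\theta$ as listed.

| $f(x_1,x_2)$ | $\theta$ for $f(c_1,c_2)$ | $\theta$ for $f(d_1,d_2)$ |
|---|---|---|
| $x_2^{-1}x_1$ | $g_2g_1^{-1}$ | $g_0g_1^{-1}g_2g_0^{-1}$ |
| $x_1x_2$ | $g_0g_2^{-1}g_3g_2^{-1}$ | $g_1g_3^{-1}g_1g_0^{-1}$ |
| $x_2x_1$ | $g_0g_1^{-1}g_3g_1^{-1}$ | $g_2g_3^{-1}g_2g_0^{-1}$ |

At $\eta=\psi$ the middle column is $(\rho,\tau,\tau\rho^2)$. Let $\chi$ be given by 2.3. On $X\setminus\Omega$ the element $g$ acts trivially, and hence so does $d_1d_2$. As $\tau\ne1$, we get $\chi\in\Omega$. Therefore an automorphism of $L$ carries $(\rho,\tau,\tau\rho^2)$ to the last column at a point of $U$, $U^a$, $U^b$ or $U^{ab}$.

On $U$ the second entry of the last column is $(\tau\rho^2)^{-1}$, whose order is not that of $\tau$. On $U^a$ and $U^b$ the first entry is $\rho^{-1}\tau^{-1}\rho$ and $\tau$ respectively, whose order is not that of $\rho$. On $U^{ab}$ the column is $(\rho^{-1},\tau^{-1},\rho^{-1}\tau^{-1}\rho^{-1})$. This forces $\rho^{-1}\tau^{-1}\rho^{-1}=\tau^{-1}\rho^{-2}$, so $\rho$ and $\tau$ commute, a contradiction.

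## 3. The case when $M$ has index at least three

For fields, the passage from rigid subgroups to valuations is well known (see [1]). Here $M$ need not even be normal, and we argue with the modules of a colored graph, a notion that goes back to Gallai [4].

*Definitions.* Let $T\le G$ with $-1\in T$. Color the edge $\{x,y\}$ of the complete graph on $D$ by the coset $T(x-y)$.

(1) A nonempty set of vertices $B$ is a *module* if, for each vertex $z\notin B$, all edges from $z$ to $B$ have the same color.

(2) Two sets *overlap* if they meet and neither contains the other. A module is *strong* if it overlaps no module.

The maps $x\mapsto tx\gamma+d$, with $t\in T$, $\gamma\in G$ and $d\in D$, permute the colors. So they preserve modules and strong modules.

(3.1) *Suppose $T\ne G$ and there is a module other than $D$ with at least two elements. Then some valuation ring $V\ne D$ is compatible with $T$ and normalized by $T$.*

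*Proof.* Let $B,B'$ be overlapping modules. Any triangle with one vertex in each of $B\setminus B'$, $B\cap B'$ and $B'\setminus B$ is monochromatic. Hence

(i) all edges joining two of these three sets have the same color $\kappa$.

The set $E=B\cup B'$ is a module. Let $K$ be a connected component of the graph on $E$ formed by the edges of color different from $\kappa$. Then $K$ is a module, and $K\ne E$ by (i). We claim that

(ii) $K$ is strong.

Suppose a module $B''$ overlaps $K$, and let $\kappa'$ be the color given by (i) for this pair. By the connectedness of $K$, $\kappa'\ne\kappa$. Hence $B''\setminus K$ is disjoint from $E$. Take $z\in B''\setminus K$ and $y\in E\setminus K$. The edge $\{y,z\}$ has color $\kappa$ because $y\notin B''$, and color $\kappa'$ because $z\notin E$. This proves (ii).

Suppose that the only strong modules are $D$ and the singletons. By (ii), the union of two overlapping modules is then monochromatic. The module in the hypothesis is not strong, so there is a monochromatic module with at least two elements. By Zorn's lemma there is a maximal one. It differs from $D$, as $T\ne G$, so it overlaps some module. Their union contradicts maximality. Thus there is a proper strong module with at least two elements, and we may assume that it contains $0$ and $1$.

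The strong modules containing $0$ form a chain. Let $V\ne D$ be the intersection of those that contain $1$. It is a strong module, and it is normalized by $T$. For $v\in V$, the involution $x\mapsto v-x$ sends $V$ to a set comparable with $V$, hence to $V$. So $V$ is an additive group.

For $z\in G$, the set $Vz$ is the least strong module containing $0$ and $z$. Hence $Vz\subseteq V$ for $z\in V$, and $V$ is a ring. Since $V$ and $Vz$ are always comparable, it is a valuation ring. If $0\ne z\in\mathfrak m_V$, then the module $Vz$ contains $0$ and $z$ but not $1$. So $1-z\in T$.

(3.2) *If $|G:M|\ge3$, then some valuation ring $V\ne D$ is compatible with $M$ and normalized by $M$.*

*Proof.* Take $T=M$. By 2.1 no triangle has three colors. Choose three elements of $G$ in distinct right cosets of $M$. The edge between any two of them is colored by the coset of one of its ends. So we can name them $p,q,r$ in such a way that $\{p,q\}$ has color $Mq$ and $\{q,r\}$ has color $Mr$. The triangles $\{0,p,r\}$ and $\{p,q,r\}$ show that $\{p,r\}$ has color $Mr$.

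Starting with $\{0,p\}$, repeatedly adjoin all vertices that are joined to the current set by edges of two different colors. The union $B$ of the resulting sets is a module. By 3.1 it suffices to show that $r\notin B$.

Suppose $r\in B$. Let $\Phi$ be a finite set containing $0,p,q,r$ and the vertices needed to reach $r$. Let $\Phi'$ be a minimal module of the colored graph on $\Phi$ containing $0$ and $p$. Then $r\in\Phi'$. Also $q\in\Phi'$, since $\{q,0\}$ and $\{q,r\}$ have different colors. Partition $\Phi'$ as in 1.4. The parts are modules of $\Phi$, so $0$ and $p$ lie in different parts. Each of $q,r$ is therefore separated from $0$ or from $p$. So all three colors $Mp,Mq,Mr$ occur between different parts, a contradiction.

(3.3) THEOREM. *If $|G:M|\ge3$, then some valuation ring other than $D$ is compatible with $N$.*

*Proof.* Let $V$ be as in 3.2 and $\mathfrak m=\mathfrak m_V$. Let $I$ be the union of the left ideals $J\subseteq\mathfrak m$ with $\hat\varphi(1+J)\not\supseteq L$. These form a chain and $\mathrm{Aut}(L)$ is finite, so $I$ is itself such an ideal. It is normalized by $M$, and hence $1+I\subseteq N$.

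(i) *If $J\subseteq\mathfrak m$ is a left ideal with $J^2\subseteq I$, then $J\subseteq I$.*

Indeed, the commutators of $1+J$ lie in $1+I$, so $\hat\varphi(1+J)$ is abelian.

(ii) *If $0\ne b\in\mathfrak m\setminus M$ and $1-b\in N$, then $\mathfrak mb\subseteq I$.*

Put $J=\mathfrak mb$ and suppose $\hat\varphi(1+J)\supseteq L$. Choose $h\in H$ with $\varphi^b(h)=1\ne\varphi(h)$. The left ideal $J'=J\cap h^{-1}Jh$ equals $J$ or $h^{-1}Jh$. So there is $y\in1+J'$ such that $\hat\varphi(y)$ does not commute with $\varphi(h)$. Then $z=hyh^{-1}y^{-1}$ lies in $H\cap(1+J)$, and $\varphi(z)\ne1$. Since $byb^{-1}\in1+b\mathfrak m\subseteq M$, we have $\varphi^{by}\sim\varphi^b$. Hence $\varphi^b(z)=1$.

The element $1-b$ fixes both $\varphi$ and $\varphi^b$. Thus $v=z(1-b)$ fixes $\varphi^b$ but not $\varphi$. Writing $z=1+\mu b$ with $\mu\in\mathfrak m$, we find
$$1-v=(1-\mu(1-b))\,b\in Mb.$$
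So $\varphi^{1-v}\sim\varphi^b$, and $v$ fixes $\varphi^{1-v}$. As $v$ commutes with $1-v$, it fixes $\varphi$. This contradiction proves (ii).

(iii) $\mathfrak m\subseteq M\cup I$.

Suppose $Y=\mathfrak m\setminus(M\cup I)$ is not empty. Assume first that there is an infinite chain $Vb_1\supsetneq Vb_2\supsetneq\cdots$ with $b_i\in Y$. Choose $i<j$ with $\hat\varphi(1-b_i)=\hat\varphi(1-b_j)$, and put
$$b=1-(1-b_j)^{-1}(1-b_i)=(1-b_j)^{-1}(b_i-b_j)\in(1+\mathfrak m)b_i.$$
Then (ii) applies to $b$ and gives $b_j\in\mathfrak mb_i=\mathfrak mb\subseteq I$, which is false.

So there is $b\in Y$ with $Vb$ minimal, and then $\mathfrak mb\subseteq M\cup I$. As $(Vb)^2\subseteq\mathfrak mb$, by (i) there is $m\in\mathfrak mb\setminus I$. Thus $m\in M$. Now $mb\in\mathfrak mb\setminus M$, so $mb\in I$. Since $m$ normalizes $V$, we get $(Vm)^2\subseteq VmVb=Vmb\subseteq I$. By (i), $m\in I$. This contradiction proves (iii).

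Let $\Sigma=(M\cap V)\setminus I$. For $m,m'\in\Sigma$, the smaller of the ideals $Vm,Vm'$ has its square in $Vmm'$. So $mm'\in\Sigma$ by (i). By 1.2, $V'=\Sigma^{-1}V$ is a valuation ring. By (iii), $\mathfrak m_{V'}\subseteq I$, so $V'$ is compatible with $N$.

Finally, every element of $G$ is a quotient of two elements of $\mathfrak m$. Hence there is $0\ne b\in\mathfrak m\setminus M$, and $b\in I$ by (iii). As $\Sigma\cap Vb=\emptyset$, we have $b^{-1}\notin V'$. Thus $V'\ne D$.

## 4. The case when $M$ has index at most two

In this section $|G:M|\le2$. Let $N_0$ be the intersection of the conjugates of $N$. Then $G^*=G/N_0$ is finite and $-1\in N_0$. Write $z^*$ for the image of $z$ in $G^*$, and put $e=|G^*|$.

If $M=G$, then $H^*=L$. Otherwise, for $\gamma\notin M$, the map $(\varphi,\varphi^\gamma)$ identifies $H^*$ with $L\times L$, and $\gamma^*$ interchanges the factors. In both cases $H^*$ has trivial centralizer and is the unique minimal normal subgroup of $G^*$.

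(4.1) *There are $w\in H^*$ and $x\in G^*$ with $C_{G^*}(w)\cap C_{G^*}(x^{-1}wx)=1$.*

*Proof.* Let $w_1\in C$, with $C$ as in 1.5. If $M=G$, take $w=w_1$, which generates $L$ together with one of its conjugates.

Otherwise let $w=(w_1,w_2)$, where $w_2\ne1$ has order different from that of $w_1$. The conjugate of $w$ by $\gamma^*$ is $(w_2',w_1')$, where $w_i'$ is the image of $w_i$ under an automorphism of $L$. By 1.5, after a further conjugation in $L\times L$ we have $\langle w_1,w_2'\rangle=L=\langle w_2,w_1'\rangle$. An element centralizing $w$ cannot interchange the factors. If it also centralizes $(w_2',w_1')$, it acts trivially on both.

The next lemma builds on the arguments of Segev [13, §2] and their development in [11] and [3]. Generation by two elements was used for a similar purpose in [10]. Let $W\subseteq G$ be the coset $w$, so $W=-W$.

(4.2) *There is a subring $R\ne D$, normalized by $N_0$, which contains $(1+u)^{-1}$ for all $u\in W$.*

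*Proof.* If $n\in N_0$ and $a\in G\setminus N_0$, then $(n+a)^*=(1+n^{-1}a)^*$ commutes with $a^*$. Hence

(i) if $C_{G^*}(a^*)\cap C_{G^*}(b^*)=1$, then $(N_0+N_0a)\cap(N_0+N_0b)\subseteq N_0$.

Let $K\subseteq G$ be the inverse image of $C_{G^*}(w)x$. For $a\in K$, the conjugate of $w$ by $a^*$ is $x^{-1}wx$. So $C_{G^*}(a^*)\cap C_{G^*}(w)=1$, and (i) applies to $a\in K$ and $b\in W$. Put
$$P=\{b\in W:1+b\in N_0\},\qquad Q=\{a\in K:1+a\in N_0\}.$$
These sets are normalized by $N_0$, and they are nonempty by 1.3. The sets $1+P$ and $1+Q$ are closed under inversion.

Let $b\in P$ and $a\in Q$. By (i), $1+a+b\in N_0$, so $(1+b)^{-1}a\in Q$ and $(1+a)^{-1}b\in P$. Thus

(ii) $(1+b)Q=Q$ and $(1+a)P=P$.

Let $U$ be the group of all $n\in N_0$ with $nP=P$ and $nQ=Q$. Let $\varepsilon=\pm ba$. Since $ba=b(1+a)-b=(1+b)a-a$, we can write $\varepsilon=b_1-b_2=a_1-a_2$ with $b_i\in P$ and $a_i\in Q$. By (i), $1+\varepsilon\in N_0$. Therefore
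$$(1+b_1)^{-1}(1+\varepsilon)=1-(1+b_1)^{-1}b_2\in1+P.$$
By (ii), $(1+\varepsilon)Q=Q$. In the same way $(1+\varepsilon)P=P$. Thus $1\pm PQ\subseteq U$.

As $UP=P$, it follows that $U\pm PQ\subseteq U$. Since $0\notin U$, the additive group generated by $PQ$ does not contain $-1$. Hence the additive group $J$ generated by $Q$ is neither $0$ nor $D$. So $R=\{r\in D:rJ\subseteq J\}$ is a proper subring normalized by $N_0$.

Let $u\in W$ and $c\in Q$, and put $a=(1+u)^{-1}c$. As $(1+u)^*$ commutes with $w$, we have $a\in K$. So $a^*$ and $(ua)^*$ have trivial common centralizer. Now $1+a=(1+c)-ua$, and (i) gives $a\in Q$. Hence $(1+u)^{-1}\in R$.

We next localize $R$, as one does with the commutative rings of Dress [2].

(4.3) *There is a submonoid $\Pi$ of $N_0$, normalized by $N_0$, such that $\Pi\cup\Pi^{-1}=N_0$, $R\cap N_0\subseteq\Pi$, and the subring generated by $\Pi$ is not $D$.*

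*Proof.* If $R$ were a division ring it would contain $W$, hence $N_0$, hence $D$ by 1.3. So it is not. Let $\mathfrak p$ be a maximal two-sided ideal of $R$ and put $\Sigma=(R\cap N_0)\setminus\mathfrak p$. Elements of $\Sigma$ normalize $R$, so they are units modulo $\mathfrak p$. As $z^e\in N_0$ for $z\in G$, each element of $R/\mathfrak p$ is a unit or is nilpotent. So the simple ring $R/\mathfrak p$ is local, and hence is a division ring. In particular $\mathfrak p\ne0$.

The set $B=R\Sigma^{-1}$ is a ring. An element of $R$ is a unit of $B$ exactly when it lies outside $\mathfrak p$. For $r\in R$ and $s\in\Sigma$, one of $rs^{-1}$ and $1-rs^{-1}=(s-r)s^{-1}$ is therefore a unit. So $B\ne D$ is a local ring. Let $\mathfrak n$ be its maximal ideal and put $T=N_0(1+\mathfrak n)$.

For $u\in W$, the elements $(1+u)^{-1}$ and $u(1+u)^{-1}$ of $B$ have sum $1$, so one of them is a unit. Also $1+u\notin\mathfrak n$. Hence

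(i) for $u\in W$, either $u\in\mathfrak n$ or $u^{-1}\in B$; moreover $T\cap W=\emptyset$.

The set $A=W\cap\mathfrak n$ is not empty, since otherwise $B$ contains $W^{-1}$, hence $N_0$, hence $D$.

Every $N_0$-conjugate $(B_i,\mathfrak n_i,A_i)$ of $(B,\mathfrak n,A)$ satisfies $R\subseteq B_i$ and satisfies (i) with the same $T$. The sets $A_i$ form a chain. Indeed, suppose $u\in A_1\setminus A_2$ and $v\in A_2\setminus A_1$, and put $t=uv^{-1}u\in W$. By (i), $t\in\mathfrak n_1$ and $t^{-1}\in\mathfrak n_2$. So $t=(1+t)(1+t^{-1})^{-1}\in T$, contrary to (i).

Let $\hat A$ be the union of the $A_i$, and put $\Pi=\{n\in N_0:\hat An\subseteq\hat A\}$. This monoid is normalized by $N_0$ and contains $R\cap N_0$. Let $n\in N_0\setminus\Pi$, and take $u\in\hat A$ with $un\notin\hat A$. Given $v\in\hat A$, choose $A_i$ containing $u$ and $v$. By (i), $n^{-1}=(un)^{-1}u\in B_i$, so $vn^{-1}\in A_i$. Thus $n^{-1}\in\Pi$.

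Finally, the additive group generated by $\hat A$ is nonzero and is stable under right multiplication by $\Pi$. It does not contain $1$, because the $A_i$ form a chain. So $\Pi$ generates a proper subring.

(4.4) THEOREM. *If $|G:M|\le2$, then some valuation ring other than $D$ is compatible with $N$.*

*Proof.* Let $\Lambda$ be the ring generated by $\Pi$. The sets $\Lambda n=n\Lambda$, $n\in N_0$, form a chain of proper additive subgroups. By 1.3 their union is $D$. Call a set *bounded* if it lies in one of them. Finite sets are bounded, and so are finite unions, finite products and additive spans of bounded sets. The set $N_0$ is not bounded.

The monoid $\Pi$ has finitely many conjugates in $G$. Each is bounded and is normalized by $N_0$. Their product $\hat\Pi$ is therefore a bounded submonoid of $N_0$, normalized by $G$, with $\hat\Pi\cup\hat\Pi^{-1}=N_0$. Put
$$Y=\{z\in G:z^e\in\hat\Pi\}.$$
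This is a normal subset of $G$, and $Y\cup Y^{-1}=G$. Since $\hat\Pi$ is normal,

(i) if $z_1,\dots,z_e\in\hat\Pi z$, then $z_1\cdots z_e\in\hat\Pi z^e$. In particular $\hat\Pi Y\subseteq Y$.

We show that $Y$ is bounded. Let $\gamma\in G$ and choose $n\in N_0$ outside the bounded set $\hat\Pi\cup\hat\Pi\gamma^{-e}$. All conjugates of $n^{-1}$ lie in $\hat\Pi$, so $n\gamma^e\in\hat\Pi(n\gamma)^e$. Hence $n\gamma\notin Y$. If $z\in Y\cap N_0\gamma$, then $n\gamma\notin\hat\Pi z$ by (i), so $z\in\hat\Pi n\gamma$. There are finitely many cosets $N_0\gamma$, so $Y$ is bounded.

We now collect factors as in Dietzmann's lemma. In a product of more than $e^2$ elements of $Y$, some $e$ factors $z_1,\dots,z_e$ lie in the same coset of $N_0$. Move them to the left, replacing the other factors by conjugates. For some $j$ all the $z_i$ lie in $\hat\Pi z_j$, so $z_1\cdots z_e\in\hat\Pi$ by (i). Consequently the monoid generated by $Y$ lies in the product of $\hat\Pi$ and $e^2$ copies of $Y$, and so it is bounded.

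The ring $V$ generated by $Y$ is thus bounded. It is a valuation ring other than $D$, normalized by $G$. It contains $R$, since $r^e\in R\cap N_0\subseteq\Pi$ for $0\ne r\in R$. By 4.2, $1+\mathfrak m_V$ does not meet $W$. Its image in $G^*$ is then a normal subgroup not containing $H^*$, and so it is trivial. Hence $1+\mathfrak m_V\subseteq N_0\subseteq N$.

## 5. The proofs of Theorem A and Corollary B

The next two lemmas are standard for fields (compare [1]).

(5.1) *Let $V,V'$ be valuation rings compatible with $N$, neither containing the other. Then $V^\times\subseteq N$.*

*Proof.* Any $t\in\mathfrak m_V$ with $t^{-1}\in\mathfrak m_{V'}$ lies in $N$, since $t=(1+t)(1+t^{-1})^{-1}$. One such element is $t=xy^{-1}$, with $x\in V\setminus V'$ and $y\in V'\setminus V$. Let $z\in V^\times$. Replacing $z$ by $z^{-1}$ if necessary, assume that $z^{-1}\in V'$. Then $zt$ is another such element, so $z\in N$.

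(5.2) *If some valuation ring $V$ satisfies $V^\times\subseteq N$, then so does one that is normalized by $M$.*

*Proof.* Put $A=\{z\in G\setminus N:1+z\in N\}$ and
$$O=\{0\}\cup A\cup\{n\in N:nA\subseteq A\}.$$
Both sets are normalized by $M$. Since $V^\times\subseteq N$, the set $A$ consists of the nonzero elements of $V\setminus N$, and these lie in $\mathfrak m_V$. Hence $V\subseteq O$. As $AA\subseteq V$ and $An=nA$ for $n\in N$, the set $O$ is multiplicatively closed. By 1.2 it is a valuation ring. No element of $A$ has its inverse in $O$, so $O^\times\subseteq N$.

*Proof of Theorem A.* Let $\mathcal V$ be the set of valuation rings compatible with $N$; it contains $D$. If some member of $\mathcal V$ has its units in $N$, we are done by 5.2, since $H\le M$ and $H\cap N=\ker\varphi$.

Otherwise $\mathcal V$ is a chain, by 5.1. Its intersection $V$ is a valuation ring, and $\mathfrak m_V$ is the union of the maximal ideals of the members of $\mathcal V$. So $V$ is the least member of $\mathcal V$, and it is normalized by $M$. Thus $H_1=H\cap V^\times$ is normal in $H$. It remains to show that $\varphi(H_1)=1$.

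Suppose instead that $\varphi(H_1)=L$. Let $\bar D=V/\mathfrak m_V$. The image $\bar H$ of $H_1$ is normal in $\bar D^\#$. Since $V$ is compatible with $N$, the map $\varphi$ induces an epimorphism $\bar\varphi:\bar H\to L$. Apply Theorem 3.3 or Theorem 4.4 to $(\bar D,\bar H,\bar\varphi)$. We get a valuation ring $\bar V\ne\bar D$ compatible with the stabilizer of $\bar\varphi$. Its inverse image $V'\subsetneq V$ is a valuation ring of $D$.

Let $z\in1+\mathfrak m_{V'}$. Then $\varphi^z$ and $\varphi$ agree on $H_1$. So for $h\in H$, the elements $\varphi^z(h)$ and $\varphi(h)$ induce the same inner automorphism of $\varphi(H_1)=L$, and hence they are equal. Thus $z\in N$. This shows that $V'\in\mathcal V$, contradicting the minimality of $V$.

*Proof of Corollary B.* Suppose that a normal subgroup of $G$ has a finite nonsolvable quotient. Then some term $H$ of its derived series maps onto a nontrivial finite perfect group, hence onto a nonabelian finite simple group $L$. The group $H$ is normal in $G$. Let $V$ be as in Theorem A, and let $\Gamma$ be the linearly ordered group $HF^\#V^\times/V^\times$.

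We argue as in [13, (6.6)]. Each $h\in H$ satisfies a nontrivial relation $\sum\alpha_ih^i=0$ over $F$. Among the left modules $V\alpha_ih^i$, the largest must occur at least twice. Hence $h^k\in F^\#V^\times$ for some $k\ge1$, and the image of $h^k$ is central in $\Gamma$. Roots are unique in a linearly ordered group, so the image of $h$ is central as well. Thus $H/(H\cap V^\times)$ is abelian and cannot map onto $L$, a contradiction.
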